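\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tY}{\widetilde{Y}}

\begin{document}

\title[Property (T) and quasi-isometries of CAT(0) groups]{Property (T) is not a quasi-isometry invariant of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kazhdan's property (T) is known not to be a quasi-isometry invariant of finitely generated groups. The classical counterexamples are central extensions, which cannot act geometrically on $\CAT(0)$ spaces. We prove that invariance also fails among $\CAT(0)$ groups. We construct two finite nonpositively curved complexes with bi-Lipschitz homeomorphic universal covers, such that one fundamental group has property (T) and the other maps onto $\Z$. Both complexes consist of flat tori glued over a triangle complex. They differ by a twist which forces property (T), and which can be undone in the universal cover by shears of bounded size.
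\end{abstract}

\maketitle

\section*{Introduction}

A finitely generated group has \emph{Kazhdan's property (T)} if each of its isometric actions on a Hilbert space has a fixed point. A \emph{$\CAT(0)$ group} is a group which acts properly and cocompactly by isometries on a proper $\CAT(0)$ space. Property (T) passes to quotients and to finite index subgroups, so no finite index subgroup of a group with property (T) maps onto $\Z$. Also, a lattice in a locally compact group has property (T) exactly when the ambient group does (see~\cite{BHV}). So if two groups act properly and cocompactly on the \emph{same} proper metric space, then either both have property (T) or neither does.

The corresponding statement for quasi-isometric groups is false, by an example attributed to Gersten and Raghunathan (see~\cite{Ge} and~\cite[Section 3.6]{BHV}). For a suitable uniform lattice $\Gamma$ in a simple Lie group, there is a central extension of $\Gamma$ by $\Z$ which has property (T) and is defined by a bounded cocycle. This extension is quasi-isometric to $\Gamma\times\Z$. Central extensions were also used by Fournier-Facio--Genevois~\cite{FG} to show that acting properly on a $\CAT(0)$ cube complex is not a quasi-isometry invariant. Carette~\cite{Ca} proved the analogous result for the Haagerup property, using generalized Baumslag--Solitar groups.

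In the Gersten--Raghunathan example $\Gamma\times\Z$ is a $\CAT(0)$ group, but the group with property (T) is not. Indeed, an infinite cyclic central subgroup of a $\CAT(0)$ group is a direct factor of a finite index subgroup~\cite[Theorem II.6.12]{BH}. This leaves the questions of whether property (T) is a quasi-isometry invariant among $\CAT(0)$ groups, and among hyperbolic groups. As far as we know, both have remained open. We answer the first.

\begin{maintheorem}
There are finite, connected, piecewise Euclidean complexes $K_0$ and $K_1$ of nonpositive curvature such that:
\begin{enumerate}
\item the universal covers of $K_0$ and $K_1$ are bi-Lipschitz homeomorphic;
\item $\pi_1(K_0)$ maps onto $\Z$; and
\item $\pi_1(K_1)$ has property (T).
\end{enumerate}
In particular, property (T) is not a quasi-isometry invariant among torsion-free $\CAT(0)$ groups.
\end{maintheorem}

Groups with property (T) have bounded orbits on all $\CAT(0)$ cube complexes, by Niblo--Roller~\cite{NRo}, while $\pi_1(K_0)$ acts on a line by translations. Hence:

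\begin{corollary}
Among $\CAT(0)$ groups, the existence of an action with unbounded orbits on a $\CAT(0)$ cube complex is not a quasi-isometry invariant.
\end{corollary}

Our complexes have very large dimension, which we have not tried to reduce. Their flat tori are essential to the argument, and we obtain no information on the question for hyperbolic groups.

Here is a sketch of the proof. We begin in Section~\ref{s:base} with a finite triangle complex $Y$ whose link has large girth. A subcomplex of $Y$, containing all the edges, has fundamental group with property (T). The classical example suggests forming a nontrivial bundle over $Y$ with fiber a torus $T$, but the center of the fundamental group would then rule out nonpositive curvature. Instead, in Section~\ref{s:tori}, we place $T$ over each edge of $Y$, and a slightly larger torus over each face $f$. The three sides of $f$ give three different embeddings of $T$ in the larger torus, which agree only on the kernel of a linear form $\ell_f$. These forms are in general position. So no direction in $T$ survives along a long path in the link of $Y$, and we deduce the link condition from this. The extra dimensions also leave room to twist the gluing over $f$, orthogonally to $\ker\ell_f$, while keeping all gluing maps isometric. The untwisted and twisted complexes are $K_0$ and $K_1$.

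In Section~\ref{s:shears} we show that, over the universal cover of $Y$, the twist can be removed by shearing along edges. The shears must be both integral and uniformly bounded. They play the role of the bounded cocycle in~\cite{Ge}; compare also the bi-Lipschitz maps between universal covers of graph manifolds constructed by Kapovich--Leeb~\cite{KL}. Finally, in Section~\ref{s:proof}, we show that the twist makes $\pi_1(K_1)$ generated by the edges of $Y$, so that it is a quotient of a group with property (T).

\section{Background}\label{s:background}

We recall facts on nonpositive curvature in Section~\ref{ss:npc}, on triangle complexes in Section~\ref{ss:triangles}, and on random permutations in Section~\ref{ss:random}.

\subsection{Nonpositive curvature}\label{ss:npc}

We follow Bridson--Haefliger~\cite{BH}. A finite piecewise Euclidean complex is \emph{nonpositively curved} if it is locally $\CAT(0)$. Its universal cover is then $\CAT(0)$ and its fundamental group is torsion-free. Near each point, such a complex is isometric to its \emph{tangent cone}, the Euclidean cone on the space of directions. By Berestovskii's theorem, a Euclidean cone is $\CAT(0)$ if and only if its base is $\CAT(1)$~\cite[Theorem II.3.14]{BH}. By Reshetnyak's theorem, gluing two $\CAT(0)$ spaces along isometric complete convex subspaces gives a $\CAT(0)$ space, in which both are convex~\cite[Theorem II.11.1]{BH}.

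\subsection{Triangle complexes}\label{ss:triangles}

In this section $Y$ is a finite connected $2$--complex with triangular faces, whose vertex links have girth at least $7$. Its universal cover $\tY$ is then a contractible simplicial complex which is systolic and satisfies a linear isoperimetric inequality (see~\cite{BH,JS}).

\begin{theorem}[\.Zuk~\cite{Z1}, Ballmann--\'Swi\c{a}tkowski~\cite{BS}]\label{t:zuk}
Suppose that each vertex link of $Y$ is connected, and that its normalized Laplacian has smallest positive eigenvalue greater than $1/2$. Then $\pi_1(Y)$ has property (T).
\end{theorem}

Enumerate the vertices of $\tY$ so that their combinatorial distance from the first vertex is nondecreasing.

\begin{lemma}\label{l:order}
Any two neighbors of a vertex $v$ which precede $v$ are at distance at most $3$ in the link of $v$.
\end{lemma}

\begin{proof}
Let $d\geq1$ be the distance of $v$ from the first vertex. In a systolic complex, the neighbors of $v$ at distance $d-1$ span a nonempty simplex in the link of $v$, and each neighbor at distance $d$ is adjacent in this link to a vertex of that simplex (see~\cite[Section 7]{JS} or~\cite{Ch}).
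\end{proof}

The next lemma is well known (compare Neumann--Reeves~\cite{NR}).

\begin{lemma}\label{l:primitive}
Every bounded integral $2$--cochain $c$ on $\tY$ is the coboundary of a bounded integral $1$--cochain.
\end{lemma}

\begin{proof}
A finitely supported real $1$--cycle is a positive combination of simple loops, with no cancellation of edges. The boundary map is injective on $2$--chains, so the linear isoperimetric inequality gives a constant $C$ with $\|\alpha\|_1\leq C\|\partial\alpha\|_1$ for all finitely supported real $2$--chains $\alpha$. By the Hahn--Banach theorem, the functional $\partial\alpha\mapsto c(\alpha)$ extends to a bounded real $1$--cochain $a'$, and $\delta a'=c$. Since $\tY$ is contractible, there are an integral $1$--cochain $a''$ with $\delta a''=c$ and a real $0$--cochain $\beta$ with $a'=a''+\delta\beta$. Then $a''+\delta\lfloor\beta\rfloor$ is an integral primitive of $c$ which differs from $a'$ by at most $1$.
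\end{proof}

\subsection{Random permutations}\label{ss:random}

Write $[n]=\{1,\ldots,n\}$. For a finite set $\Omega$, let $\ell^2_0(\Omega)$ be the space of functions on $\Omega$ with sum zero.

\begin{theorem}\label{t:random}
Fix $d\geq2$, and let $S_1,\ldots,S_d$ be independent uniform random permutations of $[n]$. As $n\to\infty$:
\begin{enumerate}
\item\label{i:norm} for fixed unitary $m\times m$ matrices $U_1,\ldots,U_d$, the norm of $\sum_j U_j\otimes S_j$ on $\C^m\otimes\ell^2_0([n])$ converges in probability to $2\sqrt{d-1}$;
\item\label{i:girth} for fixed $g$, the probability that the Schreier graph of $S_1,\ldots,S_d$ has no cycle of length less than $g$ has a positive limit; and
\item\label{i:transitive} the probability that $\langle S_1,S_2\rangle$ is transitive tends to $1$.
\end{enumerate}
\end{theorem}

For~\eqref{i:norm}, apply Bordenave--Collins~\cite[Theorem 2]{BC} to the self-adjoint dilation of this operator. The limit is the corresponding norm in the regular representation of the free group, which equals $2\sqrt{d-1}$ by Fell absorption and~\cite{AO}. Part~\eqref{i:girth} follows from the joint Poisson limit for short cycles in~\cite[Section 3.1]{DJPP}, and~\eqref{i:transitive} is due to Dixon~\cite{Di}.

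\section{The base complex}\label{s:base}

In Section~\ref{ss:complexes} we define a family of triangle complexes, using a permutation model similar to that of \.Zuk~\cite{Z2}. In Section~\ref{ss:vectors} we fix one of them and assign an integer vector to each of its faces. The complex $Y$ used in the Main Theorem will be a branched cover of this one, chosen afterwards.

\subsection{Complexes associated to permutations}\label{ss:complexes}

Let $F$ be the free group on generators $\sigma_j,\tau_j$, for $1\leq j\leq25$. All $F$--sets will be finite and nonempty.

\begin{definition}
Let $\Omega$ be an $F$--set. The complex $Y(\Omega)$ has one vertex, an oriented edge for each $x\in\Omega$, and a triangular face $f=(j,x)$ for each $j\in[25]$ and $x\in\Omega$. The sides of $f$ are numbered $0,1,2$ and are attached along the loop $e_0(f)e_1(f)e_2(f)$, where
\[ e_0(f)=x,\qquad e_1(f)=\sigma_jx,\qquad e_2(f)=\tau_jx. \]
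We call $j$ the \emph{class} of $f$. The subcomplex $Y'(\Omega)$ consists of all edges and the faces of classes $1,\ldots,17$.
\end{definition}

The \emph{incidence graph} $I(\Omega)$ has as vertices the edges and faces of $Y(\Omega)$, with an edge joining $f$ to $e_i(f)$ for each $f$ and $i$. Its vertices have valence $75$ or $3$. Let $\Lambda(\Omega)$ be the barycentric subdivision of the link of $Y(\Omega)$. Its vertices are the ends of edges and the corners of faces, and the natural map $\Lambda(\Omega)\to I(\Omega)$ is an immersion. An equivariant surjection $\Omega\to\Omega_0$ induces a covering $I(\Omega)\to I(\Omega_0)$.

We say that $\Omega$ is \emph{expanding} if each of the operators
\[ \sum_{j=1}^{17}\sigma_j,\qquad \sum_{j=1}^{17}\tau_j\sigma_j^{-1},\qquad \sum_{j=1}^{17}\tau_j^{-1} \]
has norm less than $17/2$ on $\ell^2_0(\Omega)$. The one-point $F$--set is expanding.

\begin{lemma}\label{l:baseT}
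Suppose $\Omega$ is expanding and $I(\Omega)$ has girth at least $14$. Then the link of $Y(\Omega)$ is connected and has girth at least $7$, and $\pi_1(Y'(\Omega))$ has property (T).
\end{lemma}

\begin{proof}
The girth bound follows from the immersion $\Lambda(\Omega)\to I(\Omega)$. The link of $Y'(\Omega)$ is a $51$--regular bipartite graph, joining terminal ends of edges to initial ends. Its biadjacency matrix is the sum of the three operators above. So apart from simple eigenvalues $1$ and $-1$, its normalized adjacency matrix has spectrum in $(-1/2,1/2)$. In particular both links are connected, and Theorem~\ref{t:zuk} applies to $Y'(\Omega)$.
\end{proof}

\begin{lemma}\label{l:lift}
Let $\Omega_0$ be an expanding $F$--set and let $g\geq1$. For all large $n$ there is an action of $F$ on $[n]$ such that each $\langle\sigma_j,\tau_j\rangle$ is transitive on $[n]$, the diagonal $F$--set $\Omega=\Omega_0\times[n]$ is expanding, and $I(\Omega)$ has girth at least $g$.
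\end{lemma}

\begin{proof}
Choose the action uniformly at random. We have
\[ \ell^2_0(\Omega)=\big(\ell^2_0(\Omega_0)\otimes1\big)\oplus\big(\ell^2(\Omega_0)\otimes\ell^2_0([n])\big). \]
The three operators have norm less than $17/2$ on the first summand. In each of the three sums, the terms act on $[n]$ as $17$ independent uniform permutations, so on the second summand the norms converge in probability to $8$. Thus expansion and transitivity hold with probability tending to $1$.

The graph $I(\Omega)$ covers the incidence graph of the one-point $F$--set, whose fundamental group is $F$. Passing through a face of class $j$ applies one of $\sigma_j$, $\tau_j$, $\tau_j\sigma_j^{-1}$ or their inverses. So a cycle of length less than $g$ in $I(\Omega)$ gives a nontrivial element of $F$, of length less than $g$, which fixes a point of $[n]$. By Theorem~\ref{t:random}\eqref{i:girth}, the probability that there is no such element has a positive limit.
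\end{proof}

\subsection{Assigning vectors to faces}\label{ss:vectors}

Call two distinct faces \emph{close} if their distance in the incidence graph is at most $8$. Each face is close to at most $N:=75^9$ others. Put $r=2N+2$. Applying Lemma~\ref{l:lift} to the one-point set, we fix for the rest of the paper an expanding $F$--set $\Omega_0$ such that:
\begin{itemize}
\item $I(\Omega_0)$ has girth greater than $2r$;
\item each $\langle\sigma_j,\tau_j\rangle$ is transitive on $\Omega_0$; and
\item $|\Omega_0|>4r(N+1)$.
\end{itemize}
Let $\cF_0$ be the set of faces of $Y(\Omega_0)$. We group the last eight classes into the \emph{pairs} $\{18,19\}$, $\{20,21\}$, $\{22,23\}$ and $\{24,25\}$. Let $\omega=e^{2\pi\sqrt{-1}/3}$. For a face $f$ of class $j$ in any $Y(\Omega)$, define
\[ t(f)=\begin{cases}0&\text{if }j\leq17,\\ 1&\text{if }18\leq j\leq21,\\ \omega&\text{if }22\leq j\leq25.\end{cases} \]

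\begin{lemma}\label{l:color}
There is a coloring $\kappa:\cF_0\to[r]$ such that close faces have different colors, and each color occurs in exactly one of the two classes of each pair.
\end{lemma}

\begin{proof}
Divide $[r]$ into two halves of size $N+1$. Allot one half to the even classes and the other to the odd classes. For each of the last eight classes and each color allotted to it, give that color to one face of that class. These $4r$ faces can be chosen distinct and pairwise not close, since each class has more than $4r(N+1)$ faces. Now color the remaining faces one at a time, from their allotted halves. At most $N$ colors are forbidden at each step.
\end{proof}

Let $b_1,\ldots,b_r$ be the standard basis of $\Z^r$, and write $|\cdot|$ for the Euclidean norm. If $\Omega\to\Omega_0$ is equivariant, then any data assigned to faces in $\cF_0$ will be pulled back to the faces of $Y(\Omega)$ without change of notation.

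\begin{proposition}\label{p:vectors}
There are nonzero vectors $\lambda_f\in\Z^r$, for $f\in\cF_0$, with the following properties.
\begin{enumerate}
\item\label{i:generic} The vectors of any $r$ distinct faces are linearly independent.
\item\label{i:near} For each $f$, we have $\big\|\lambda_f/|\lambda_f|-b_{\kappa(f)}\big\|_1<1/5$.
\item\label{i:onto} If $S\subset\cF_0$ consists of fewer than $r$ faces, all of different colors, then the map $\Z^r\to\Z^S$ given by $y\mapsto(\lambda_f\cdot y)_{f\in S}$ is onto.
\item\label{i:generate} Let $\Omega\to\Omega_0$ be equivariant and let $t\in\{1,\omega\}$. Suppose $(W_x)_{x\in\Omega}$ are subgroups of $\Z^r$ such that, for each face $f$ of $Y(\Omega)$ with $t(f)=t$:
\begin{enumerate}
\item $\lambda_f\in W_{e_0(f)}$; and
\item if $y\in W_{e_0(f)}$ and $\lambda_f\cdot y=0$, then $y\in W_{e_1(f)}\cap W_{e_2(f)}$.
\end{enumerate}
Then $W_x=\Z^r$ for all $x\in\Omega$.
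\end{enumerate}
\end{proposition}

Property~\eqref{i:generic} will give nonpositive curvature, properties~\eqref{i:near} and~\eqref{i:onto} the bi-Lipschitz homeomorphism, and property~\eqref{i:generate} will give property (T). The choice $\lambda_f=b_{\kappa(f)}$ satisfies all but~\eqref{i:generic}, and we deform it using the next lemma.

\begin{lemma}\label{l:sieve}
Let $z\in\Z^n$ and let $\cP_1,\ldots,\cP_k$ be finite sets of integer polynomials in $n$ variables. Suppose that each $\cP_i$ has complex zero set which is empty or of codimension at least $2$, and has values at $z$ with greatest common divisor $1$. Then there is a nonzero polynomial $Q$ with the following property. For each $w\in\Z^n$ with $Q(w)\neq0$ there is a $d\geq1$ such that, for every multiple $m$ of $d$, the values of each $\cP_i$ at $z+mw$ have greatest common divisor $1$.
\end{lemma}

\begin{proof}
Let $Z$ be the union of the zero sets, so that $z\notin Z$. The set $\{a(p-z)\mid a\in\C,\ p\in Z\}$ has dimension less than $n$, and we let $Q$ be a nonzero polynomial vanishing on it. If $Q(w)\neq0$ then the line $z+\C w$ misses $Z$. So the polynomials $P(z+Xw)$, for $P\in\cP_i$, generate the unit ideal of $\Q[X]$, and the ideal they generate in $\Z[X]$ contains a positive integer $d_i$. Let $m$ be a multiple of $d=d_1\cdots d_k$. A prime dividing all values of $\cP_i$ at $z+mw$ would divide $d_i$, hence $m$, and hence all values of $\cP_i$ at $z$.
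\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:vectors}]
Regard the coordinates of the $\lambda_f$ as variables, and let $z$ be the point at which each $\lambda_f$ equals $b_{\kappa(f)}$. We express~\eqref{i:onto} and~\eqref{i:generate} using sets of polynomials as in Lemma~\ref{l:sieve}.

For a nonempty set $S$ as in~\eqref{i:onto}, take the maximal minors of the matrix with rows $\lambda_f$, for $f\in S$. Their zero set has codimension $r-|S|+1\geq2$, and one of them is $\pm1$ at $z$. The map in~\eqref{i:onto} is onto when they have greatest common divisor $1$.

For~\eqref{i:generate}, fix $x\in\Omega_0$, a pair of classes $J$ and a color $k$. One class of $J$ contains a face $f_0$ of color $k$, and the other class $j$ contains no such face. Since $\langle\sigma_j,\tau_j\rangle$ is transitive on the finite set $\Omega_0$, some positive word in $\sigma_j,\tau_j$ takes $x_0:=e_0(f_0)$ to $x$. That is, there are faces $f_1,\ldots,f_q$ of class $j$ and edges $x_1,\ldots,x_q=x$ with
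\[ e_0(f_i)=x_{i-1}\quad\text{and}\quad x_i\in\{e_1(f_i),e_2(f_i)\}\qquad(1\leq i\leq q). \]
Define vectors of polynomials by $y_0=\lambda_{f_0}$ and
\[ y_i=(\lambda_{f_i}\cdot\lambda_{f_i})\,y_{i-1}-(\lambda_{f_i}\cdot y_{i-1})\,\lambda_{f_i}. \]
Then $\lambda_{f_i}\cdot y_i=0$, and every $y_i$ equals $b_k$ at $z$. Put $y(x,J,k)=y_q$, and let $D(x,J)$ be the determinant of $y(x,J,1),\ldots,y(x,J,r)$. This polynomial equals $1$ at $z$, and involves only faces whose class is in $J$. For each $t\in\{1,\omega\}$ there are two pairs $J,J'$ whose faces have $t(f)=t$, and we take the set $\{D(x,J),D(x,J')\}$. These are nonzero polynomials in disjoint sets of variables, so their common zero set is empty or has codimension $2$.

Suppose that an integer point $(\lambda_f)$ makes $D(x,J)$ and $D(x,J')$ coprime. Let the subgroups in~\eqref{i:generate} be given, and let $\tilde x\in\Omega$ map to $x$. Each sequence above lifts to a sequence of faces $\tilde f_i$ and edges $\tilde x_i$ of $Y(\Omega)$ with $\tilde x_q=\tilde x$. By (a), $y_0\in W_{\tilde x_0}$. If $y_{i-1}\in W_{\tilde x_{i-1}}$, then $y_i\in W_{\tilde x_{i-1}}$ by (a), and so $y_i\in W_{\tilde x_i}$ by (b). Therefore $W_{\tilde x}$ contains each $y(x,J,k)$, and hence contains $D(x,J)\Z^r$. It likewise contains $D(x,J')\Z^r$, so $W_{\tilde x}=\Z^r$.

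Now apply Lemma~\ref{l:sieve} to all of these sets. Conditions~\eqref{i:generic} and~\eqref{i:near} define a nonempty open subset of real space, invariant under positive scaling. It therefore contains an integer point $w$ with $Q(w)\neq0$, and it contains $z+mw$ for all large $m$. Taking $m$ to be a large multiple of $d$ gives all four properties.
\end{proof}

\section{Complexes of flat tori}\label{s:tori}

In this section $\Omega$ is any expanding $F$--set with an equivariant map to $\Omega_0$, and $Y=Y(\Omega)$. Since $I(\Omega)$ covers $I(\Omega_0)$, Lemma~\ref{l:baseT} applies to $\Omega$. We define the tori in Section~\ref{ss:tori} and glue them in Section~\ref{ss:gluing}. In Section~\ref{ss:curvature} we prove that the resulting complexes are nonpositively curved once $I(\Omega)$ has large enough girth.

\subsection{The torus of a face}\label{ss:tori}

Let $\cO=\Z[\omega]$, let $V=\C^r$ with its standard Hermitian form, and put $L=\cO^r$ and $T=V/L$. For a face $f$, define the linear form $\ell_f:V\to\C$ by $\ell_f(v)=\lambda_f\cdot v$. By Proposition~\ref{p:vectors}\eqref{i:onto}, we have $\ell_f(L)=\cO$.

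Let $E_f=V\oplus\C$, with the Hermitian norm
\[ \|(v,a)\|^2=|v|^2+\frac{|a|^2-|\ell_f(v)|^2}{2|\lambda_f|^2}. \]
This is positive definite, since $|\ell_f(v)|\leq|\lambda_f|\,|v|$. For $i=0,1,2$, the map
\[ \phi_{f,i}:V\to E_f,\qquad \phi_{f,i}(v)=(v,\omega^i\ell_f(v)), \]
is a linear isometric embedding. If $i\neq k$, then
\begin{equation}\label{e:meet}
\phi_{f,i}(v)=\phi_{f,k}(v')\quad\Longleftrightarrow\quad v=v'\text{ and }\ell_f(v)=0.
\end{equation}
The lattice
\[ M_f=\{(v,a)\in L\oplus\cO\mid a-\ell_f(v)\in(1-\omega)\cO\} \]
contains each $\phi_{f,i}(L)$. It is generated by these subgroups, because $\phi_{f,0}(v)-\phi_{f,1}(v)=(0,(1-\omega)\ell_f(v))$. Put $T_f=E_f/M_f$. Projection to $V$ induces a map $T_f\to T$ which is a left inverse of each induced map $\phi_{f,i}:T\to T_f$. In particular, these three maps of tori are injective.

We define the \emph{twist} of $f$ to be
\[ c_f=\phi_{f,0}(t(f)\lambda_f)\in M_f. \]
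Since $\lambda_f$ is orthogonal to $\ker\ell_f$, equation~\eqref{e:meet} shows that $c_f$ is orthogonal to $\bigcap_i\phi_{f,i}(V)$. The orthogonal complement of an intersection is the sum of the orthogonal complements. So we may choose, depending only on the image of $f$ in $\cF_0$, vectors $u_{f,i}\in E_f$ with
\begin{equation}\label{e:u}
u_{f,i}\perp\phi_{f,i}(V)\qquad\text{and}\qquad u_{f,0}+u_{f,1}+u_{f,2}=c_f.
\end{equation}
Put $h_{f,i}=\sum_{k<i}u_{f,k}$ for $0\leq i\leq3$. Thus $h_{f,0}=0$, and $h_{f,3}=c_f$ is also zero in $T_f$. Fix $R>2\max_{f,i}\|u_{f,i}\|$.

\subsection{Gluing the tori}\label{ss:gluing}

Let $\eps\in\{0,1\}$. For each edge $x$ of $Y$, the \emph{strip} of $x$ is a copy of $T\times[0,1]$, with the product metric in which the interval has length $R$. For each face $f$, let $\Delta_f$ be a Euclidean triangle with vertices $P_0,P_1,P_2$ and $P_3=P_0$, whose side $P_iP_{i+1}$ has length $(R^2-\eps\|u_{f,i}\|^2)^{1/2}$. Such a triangle exists by the choice of $R$. The \emph{prism} of $f$ is the metric product $T_f\times\Delta_f$.

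\begin{definition}\label{d:K}
The space $K_\eps$ is obtained from the disjoint union of the strips and prisms by gluing the strip of $e_i(f)$ to the prism of $f$, for each $f$ and $i$, using the map
\[ \iota^\eps_{f,i}(p,s)=\big(\phi_{f,i}(p)+\eps(h_{f,i}+su_{f,i}),\ (1-s)P_i+sP_{i+1}\big). \]
\end{definition}

By~\eqref{e:u} and the choice of side lengths, each gluing map is injective, affine and locally isometric. Two sides of a prism overlap only over a vertex of $\Delta_f$. An identification there between points of strips has the form $(p,1)\sim(p,0)$, with the same $p\in T$. So all equivalence classes are finite. Triangulate the prisms so that the images of the strips are subcomplexes. Choose a triangulation of $T\times[0,1]$ which refines all the induced ones and is the same at both ends, and extend it to subdivisions of the prisms. This makes $K_\eps$ a finite piecewise Euclidean complex. Forgetting the tori gives a map $K_\eps\to Y$.

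The point $(0,1)$ of the strip of $e_i(f)$ is identified with the point $(0,0)$ of the strip of $e_{i+1}(f)$, with indices modulo $3$. Since the link of $Y$ is connected, the points $(0,0)$ and $(0,1)$ of all strips thus become a single point $o$. In particular $K_\eps$ is connected. We use $o$ as basepoint.

\subsection{Nonpositive curvature of the complexes}\label{ss:curvature}

\begin{proposition}\label{p:npc}
There is a constant $g$, independent of $\Omega$, such that if $I(\Omega)$ has girth at least $g$ then $K_0$ and $K_1$ are nonpositively curved.
\end{proposition}

\begin{proof}
Let $p\in K_\eps$. Define a finite connected bipartite graph $\Theta$ whose vertices are the preimages of $p$ in the strips and prisms, with an edge for each gluing map that sends one to another. For each vertex $q$ of $\Theta$, let $C_q$ be the tangent cone at $q$ of its strip or prism. This is a closed convex cone in a Euclidean space. The tangent cone $C$ of $K_\eps$ at $p$ is obtained by gluing the $C_q$ according to $\Theta$, using the derivatives of the gluing maps. We must show that $C$ is $\CAT(0)$.

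If $p$ does not lie over the vertex of $Y$, then $\Theta$ is a point or a star, and Reshetnyak's theorem applies. So suppose $p$ lies over the vertex. Then each vertex of $\Theta$ lies over an end of an edge or a corner of a face, and we get a map $\Theta\to\Lambda(\Omega)$. This is an immersion, since the gluing maps are injective. Hence $\Theta$ immerses in $I(\Omega)$ and in $I(\Omega_0)$.

Let $\widetilde\Theta$ be the universal covering tree of $\Theta$, and let $\widetilde C$ be the cone obtained by gluing copies of the $C_q$ according to $\widetilde\Theta$. By repeated use of Reshetnyak's theorem, $\widetilde C$ is $\CAT(0)$ and the part of $\widetilde C$ over any subtree is convex. Let $\Sigma$, $\widetilde\Sigma$ and $\Sigma_q$ be the spaces of directions of $C$, $\widetilde C$ and $C_q$, with their length metrics. Then $\widetilde\Sigma$ is $\CAT(1)$, and $\Sigma$ is its quotient by $\pi_1(\Theta)$.

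\begin{lemma}\label{l:angle}
There is an $\eta>0$, independent of $\Omega$, $\eps$ and $p$, such that if $q$ and $q'$ are strip vertices at distance $2r$ in $\widetilde\Theta$, then $d(\Sigma_q,\Sigma_{q'})\geq\eta$.
\end{lemma}

\begin{proof}
The path from $q$ to $q'$ maps to a reduced path of length $2r$ in $I(\Omega_0)$. By the choice of $\Omega_0$, it passes through $r$ distinct faces $f_1,\ldots,f_r$ in $\cF_0$.

A point of $C_q\cap C_{q'}$ lies in the cone of every strip vertex on this path. Each of these cones is $V\times[0,\infty)$. Two consecutive ones lie over different sides of a corner of some $\Delta_{f_k}$. So by~\eqref{e:meet} they meet exactly in $\ker\ell_{f_k}\times\{0\}$, where they are identified by the identity map. The kernels of $\ell_{f_1},\ldots,\ell_{f_r}$ have zero intersection, by Proposition~\ref{p:vectors}\eqref{i:generic}. Thus $C_q$ and $C_{q'}$ meet only at the apex, and by compactness they make a positive angle.

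This angle can be computed in the convex union of the cones along the path. It therefore depends only on $\eps$ and on the image of the path in $\Lambda(\Omega_0)$. There are finitely many such images, and we let $\eta$ be the least of the angles.
\end{proof}

Choose $g$ with $\eta\lfloor(g-2)/(2r)\rfloor\geq2\pi$, and suppose $I(\Omega)$ has girth at least $g$. Let $1\neq\gamma\in\pi_1(\Theta)$ and $\xi\in\Sigma_q$. The geodesic from $q$ to $\gamma q$ in $\widetilde\Theta$ has length at least $g$. Any path from $\xi$ to $\gamma\xi$ passes successively through the sets $\Sigma_{q'}$, for the strip vertices $q'$ on this geodesic. So Lemma~\ref{l:angle} gives $d(\xi,\gamma\xi)\geq2\pi$.

It follows that $\widetilde\Sigma\to\Sigma$ is a locally isometric covering which preserves all distances less than $\pi$. A geodesic triangle in $\Sigma$ of perimeter less than $2\pi$ lifts to a closed geodesic triangle, and this lift has diameter less than $\pi$. So the lift projects isometrically, and the $\CAT(1)$ inequality descends to $\Sigma$. Hence $C$ is $\CAT(0)$.
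\end{proof}

From now on we use Lemma~\ref{l:lift} to fix an expanding $\Omega\to\Omega_0$ such that $I(\Omega)$ has girth at least $g$.

\section{Bounded shears}\label{s:shears}

In this section we compare the universal covers of $K_0$ and $K_1$. The main step, in Section~\ref{ss:equations}, is to solve a system of linear equations on $\tY$. The homeomorphism is then constructed in Section~\ref{ss:homeo}. We pull back all of our notation to the faces $f$ of $\tY$, and write $v_i(f)$ for the initial vertex of $e_i(f)$.

\subsection{Solving the equations}\label{ss:equations}

\begin{proposition}\label{p:shears}
There is a bounded function $n$ from the edges of $\tY$ to $L$ such that, for every face $f$ of $\tY$,
\begin{equation}\label{e:shear}
c_f+\sum_{i=0}^2\phi_{f,i}\big(n(e_i(f))\big)=0.
\end{equation}
\end{proposition}

The $V$--component of~\eqref{e:shear} will be handled by Lemma~\ref{l:primitive}. For the last coordinate we need two further lemmas. By Proposition~\ref{p:vectors}\eqref{i:generic}, the formula
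\[ \|v\|_*=\max_{f\in\cF_0}|\ell_f(v)|/|\lambda_f| \]
defines a norm on $V$.

\begin{lemma}\label{l:interpolate}
There is a constant $C\geq0$ with the following property. Let $S\subset\cF_0$ be a nonempty set of fewer than $r$ faces, all of different colors, and let $a_f\in\cO$ for $f\in S$. Then there is a $v\in L$ with $\ell_f(v)=a_f$ for all $f\in S$, and
\[ \|v\|_*\leq\frac32\max_{f\in S}\frac{|a_f|}{|\lambda_f|}+C. \]
\end{lemma}

\begin{proof}
We first look for a solution $v'\in V$ supported on the coordinates $\kappa(S)$. Divide the equation for $f$ by $|\lambda_f|$. By Proposition~\ref{p:vectors}\eqref{i:near}, the resulting square matrix differs from the identity by a matrix whose rows have $\ell^1$--norm less than $1/5$. So there is a solution with $\|v'\|_\infty\leq\frac54\max_{f\in S}|a_f|/|\lambda_f|$. By the same property, $\|v'\|_*\leq\frac65\|v'\|_\infty$.

By Proposition~\ref{p:vectors}\eqref{i:onto} there is also a solution in $L$. Since the $\ell_f$ have integer coefficients, the solutions in $L$ form a translate of a cocompact lattice in the affine space of all solutions. So one of them is within a distance of $v'$ which depends only on $S$. There are finitely many sets $S$.
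\end{proof}

\begin{lemma}\label{l:potential}
Let $\mu$ be a bounded function from the faces of $\tY$ to $\cO$. Then there is a bounded function $\psi$ from the vertices of $\tY$ to $L$ such that, for every face $f$,
\begin{equation}\label{e:potential}
\sum_{i=0}^2\omega^i\ell_f\big(\psi(v_i(f))\big)=\mu(f).
\end{equation}
\end{lemma}

\begin{proof}
Enumerate the vertices as in Section~\ref{ss:triangles}. We say that a face \emph{belongs to} the two later of its three vertices.

Suppose two distinct faces belong to $v$. Each contains a neighbor of $v$ which precedes $v$. By Lemma~\ref{l:order}, their corners at $v$ are joined by a reduced path of positive length at most $8$ in the subdivided link $\Lambda(\Omega)$. This path maps to a reduced path in $I(\Omega_0)$, which is shorter than the girth. So the two faces have distinct, close images in $\cF_0$. It follows that the faces belonging to $v$ map injectively to a set of at most $N+1<r$ faces in $\cF_0$, all of different colors.

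Let $A$ be a bound for $|\mu|$, and put $B=3A+6+4C$. We define $\psi$ in order, keeping $\|\psi\|_*\leq B$. As soon as $\psi$ is defined at the earliest vertex $v_k(f)$ of a face $f$, form the remainder
\[ \rho_f=\mu(f)-\omega^k\ell_f\big(\psi(v_k(f))\big)\in\cO. \]
By rounding $\rho_f/2$ to a nearest element of $\cO$, write $\rho_f$ as a sum of two elements of $\cO$ of modulus at most $|\rho_f|/2+1$. Allot one to each of the two vertices $v$ to which $f$ belongs, and call it $\rho_{f,v}$. Since $|\lambda_f|\geq1$,
\[ |\rho_{f,v}|/|\lambda_f|\leq(A+B)/2+1. \]

When we reach a vertex $v$, the number $\rho_{f,v}$ has been defined for each face $f$ belonging to $v$. If there are no such faces, put $\psi(v)=0$. Otherwise Lemma~\ref{l:interpolate} gives $\psi(v)\in L$ such that $\omega^i\ell_f(\psi(v))=\rho_{f,v}$ whenever $f$ belongs to $v$ and $v=v_i(f)$, and such that
\[ \|\psi(v)\|_*\leq\frac32\left(\frac{A+B}{2}+1\right)+C=B. \]
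This completes the induction, and~\eqref{e:potential} holds by construction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:shears}]
Apply Lemma~\ref{l:primitive} to each coordinate of $L\cong\Z^{2r}$. We obtain a bounded $L$--valued $1$--cochain $a$ with $\sum_ia(e_i(f))=-t(f)\lambda_f$ for all $f$. The element $c_f+\sum_i\phi_{f,i}(a(e_i(f)))$ of $M_f$ has $V$--component zero, so its last coordinate lies in $(1-\omega)\cO=(1-\omega^{-1})\cO$. Hence
\[ c_f+\sum_i\phi_{f,i}\big(a(e_i(f))\big)=\big(0,(1-\omega^{-1})\mu(f)\big) \]
for a bounded $\cO$--valued function $\mu$. Let $\psi$ be given by Lemma~\ref{l:potential}. Since $\delta\psi(e_i(f))=\psi(v_{i+1}(f))-\psi(v_i(f))$, with indices modulo $3$, we have
\[ \sum_i\phi_{f,i}\big(\delta\psi(e_i(f))\big)=\Big(0,\sum_i(\omega^{i-1}-\omega^i)\ell_f\big(\psi(v_i(f))\big)\Big)=\big(0,(\omega^{-1}-1)\mu(f)\big). \]
So $n=a+\delta\psi$ is as required.
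\end{proof}

\subsection{The homeomorphism}\label{ss:homeo}

\begin{proposition}\label{p:bilip}
The universal covers of $K_0$ and $K_1$ are bi-Lipschitz homeomorphic.
\end{proposition}

\begin{proof}
Let $\widehat K_\eps$ be obtained as in Definition~\ref{d:K}, but with a strip for each edge of $\tY$ and a prism for each face of $\tY$. This is a covering of $K_\eps$ with deck group $\pi_1(Y)$, and it is connected because $\tY$ and its links are. A bi-Lipschitz homeomorphism of length spaces lifts to one of their universal covers, so it is enough to find a bi-Lipschitz homeomorphism $\widehat K_0\to\widehat K_1$.

Let $n$ be given by Proposition~\ref{p:shears}. On the strip of an edge $e$ we use the shear
\[ (p,s)\mapsto(p+s\,n(e),s). \]
For a face $f$, identify the triangles $\Delta_f$ for $\eps=0$ and $\eps=1$ by barycentric coordinates. By~\eqref{e:u} and~\eqref{e:shear}, the three vectors $w_{f,i}=u_{f,i}+\phi_{f,i}(n(e_i(f)))$ have sum zero. So there is an affine map $A_f:\Delta_f\to E_f$ with $A_f(P_0)=0$ and $A_f(P_{i+1})-A_f(P_i)=w_{f,i}$. On the prism of $f$ we use the shear
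\[ (q,y)\mapsto(q+A_f(y),y). \]

Since $n$ takes values in $L$, we have $A_f(P_i)-h_{f,i}\in M_f$. Therefore, in $T_f$,
\[ \phi_{f,i}(p)+A_f\big((1-s)P_i+sP_{i+1}\big)=\phi_{f,i}\big(p+s\,n(e_i(f))\big)+h_{f,i}+su_{f,i}. \]
This says that the shears carry the gluing map $\iota^0_{f,i}$ to $\iota^1_{f,i}$. Each shear is a homeomorphism, so together they induce a homeomorphism $\widehat K_0\to\widehat K_1$. As $n$ is bounded and $\cF_0$ is finite, only finitely many different shears occur. They have a common bi-Lipschitz constant, which is then also a bi-Lipschitz constant for the length metrics on $\widehat K_0$ and $\widehat K_1$.
\end{proof}

\section{Proof of the Main Theorem}\label{s:proof}

It remains to study the two fundamental groups.

\begin{proposition}\label{p:onto}
The group $\pi_1(K_0)$ maps onto $\Z^{2r}$.
\end{proposition}

\begin{proof}
Map each strip to $T$ by $(p,s)\mapsto p$, and each prism to $T$ using the projection $T_f\to T$. When $\eps=0$ these maps respect the gluing. The resulting map $K_0\to T$ is the identity on the end $T\times\{0\}$ of any strip, so it is onto on fundamental groups.
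\end{proof}

\begin{proposition}\label{p:T}
The group $G=\pi_1(K_1,o)$ has property (T).
\end{proposition}

\begin{proof}
For $x\in\Omega$, write $x$ also for the element of $G$ represented by the loop $\{0\}\times[0,1]$ in the strip of $x$. For $v\in L=\pi_1(T)$, let $[v]_x\in G$ be represented by the corresponding loop in the end $T\times\{0\}$ of that strip.

Let $f$ be a face and put $x_i=e_i(f)$. The prism of $f$, based at $(0,P_0)$, has fundamental group $M_f$. The homomorphism $M_f\to G$ satisfies
\begin{equation}\label{e:relations}
\begin{aligned}
\phi_{f,0}(v)&\mapsto[v]_{x_0}, &\qquad \phi_{f,1}(v)&\mapsto x_0[v]_{x_1}x_0^{-1},\\
\phi_{f,2}(v)&\mapsto x_0x_1[v]_{x_2}(x_0x_1)^{-1}, & c_f&\mapsto x_0x_1x_2.
\end{aligned}
\end{equation}
The last formula holds because the loop $x_0x_1x_2$ runs in the prism, and its projection to $T_f$ lifts to a path in $E_f$ from $0$ to $h_{f,3}=c_f$. By the definition of $c_f$, we get
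\begin{equation}\label{e:face}
x_0x_1x_2=[t(f)\lambda_f]_{x_0}.
\end{equation}

Let $H\leq G$ be generated by the elements $x\in\Omega$. For the faces of $Y'(\Omega)$, the right-hand side of~\eqref{e:face} is trivial. So $H$ is a quotient of $\pi_1(Y'(\Omega))$, and has property (T) by Lemma~\ref{l:baseT}. We will show that $H=G$.

Fix $t\in\{1,\omega\}$, and put $W_x=\{y\in\Z^r\mid[ty]_x\in H\}$. These subgroups satisfy condition (a) of Proposition~\ref{p:vectors}\eqref{i:generate}, by~\eqref{e:face}. If $\lambda_f\cdot y=0$, then the three elements $\phi_{f,i}(ty)$ are equal. So by~\eqref{e:relations}, the three elements $[ty]_{x_i}$ are conjugate by elements of $H$, which gives condition (b). Hence $W_x=\Z^r$ for all $x$. Since $L=\Z^r+\omega\Z^r$, the subgroup $H$ contains every $[v]_x$. Since $M_f$ is generated by the subgroups $\phi_{f,i}(L)$, it follows from~\eqref{e:relations} that $H$ contains the image of every $M_f$.

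Let $(K',o')\to(K_1,o)$ be the connected covering corresponding to $H$. By the previous paragraph, each strip lifts to $K'$ with $(0,0)$ sent to $o'$, and each prism lifts with $(0,P_0)$ sent to $o'$. The loops $x_0$ and $x_1$ lie in $H$, so the lift of the prism of $f$ sends each of the three points $\iota^1_{f,i}(0,0)$ to $o'$. By uniqueness of lifts, it agrees with the lifts of all three strips glued to it. These lifts therefore define a section $K_1\to K'$. So the covering is trivial, and $H=G$.
\end{proof}

By Proposition~\ref{p:npc}, the complexes $K_0$ and $K_1$ are nonpositively curved, so their fundamental groups are torsion-free $\CAT(0)$ groups. By Proposition~\ref{p:bilip} and the \v{S}varc--Milnor lemma, these groups are quasi-isometric. The group $\pi_1(K_0)$ maps onto $\Z$ by Proposition~\ref{p:onto}, so it does not have property (T), while $\pi_1(K_1)$ has property (T) by Proposition~\ref{p:T}. This proves the Main Theorem.

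\begin{thebibliography}{DJPP}

\bibitem[AO]{AO} C. A. Akemann and P. A. Ostrand, \emph{Computing norms in group $C^*$-algebras}, Amer. J. Math. 98 (1976).

\bibitem[BS]{BS} W. Ballmann and J. \'Swi\c{a}tkowski, \emph{On $L^2$-cohomology and property (T) for automorphism groups of polyhedral cell complexes}, Geom. Funct. Anal. 7 (1997).

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem[BC]{BC} C. Bordenave and B. Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. 190 (2019); arXiv:1801.00876.

\bibitem[BH]{BH} M. R. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem[Ca]{Ca} M. Carette, \emph{The Haagerup property is not invariant under quasi-isometry}, with appendices by K. Whyte and by S. Arnt, T. Pillon and A. Valette, arXiv:1403.5446.

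\bibitem[Ch]{Ch} V. Chepoi, \emph{Graphs of some CAT(0) complexes}, Adv. in Appl. Math. 24 (2000).

\bibitem[Di]{Di} J. D. Dixon, \emph{The probability of generating the symmetric group}, Math. Z. 110 (1969).

\bibitem[DJPP]{DJPP} I. Dumitriu, T. Johnson, S. Pal and E. Paquette, \emph{Functional limit theorems for random regular graphs}, Probab. Theory Related Fields 156 (2013); arXiv:1109.4094.

\bibitem[FG]{FG} F. Fournier-Facio and A. Genevois, \emph{No quasi-isometric rigidity for proper actions on CAT(0) cube complexes}, arXiv:2208.07102.

\bibitem[Ge]{Ge} S. M. Gersten, \emph{Bounded cocycles and combings of groups}, Internat. J. Algebra Comput. 2 (1992).

\bibitem[JS]{JS} T. Januszkiewicz and J. \'Swi\c{a}tkowski, \emph{Simplicial nonpositive curvature}, Publ. Math. Inst. Hautes \'Etudes Sci. 104 (2006).

\bibitem[KL]{KL} M. Kapovich and B. Leeb, \emph{3-manifold groups and nonpositive curvature}, Geom. Funct. Anal. 8 (1998).

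\bibitem[NR]{NR} W. D. Neumann and L. Reeves, \emph{Central extensions of word hyperbolic groups}, Ann. of Math. 145 (1997).

\bibitem[NRo]{NRo} G. A. Niblo and M. A. Roller, \emph{Groups acting on cubes and Kazhdan's property (T)}, Proc. Amer. Math. Soc. 126 (1998).

\bibitem[Z1]{Z1} A. \.Zuk, \emph{La propri\'et\'e (T) de Kazhdan pour les groupes agissant sur les poly\`edres}, C. R. Acad. Sci. Paris S\'er. I Math. 323 (1996).

\bibitem[Z2]{Z2} A. \.Zuk, \emph{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. 13 (2003).

\end{thebibliography}

\end{document}
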